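\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newenvironment{procl}[1]{\medskip\par\noindent{\bf #1.} \it}{\par\medskip}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\pf}[1]{\medskip\par\noindent{\it #1:}}

\title{Matsaev's ideal and operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a diagonal normal operator whose spectrum is a segment with an
arbitrarily small disk attached. We prove that all perturbations of $N$ from
an operator ideal have invariant subspaces if and only if this ideal is
contained in Matsaev's ideal. We also prove that the $\log\log$ condition in
the Lyubich--Matsaev theorem cannot be weakened, and that a perturbation of a
normal operator of class $S_p$, $p>2$, may have no invariant subspaces.
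\end{abstract}

\subsection*{Introduction}

For a compact operator $K$ in a separable complex Hilbert space, let
$s_1(K)\ge s_2(K)\ge\dots$ be its singular values. The Schatten class $S_p$
is defined by the condition $\sum s_j^p<\infty$, and Matsaev's ideal
$S_\omega$, which contains all these classes, by
$$\sum_j \frac{s_j(K)}{j}<\infty .$$
A bounded operator in an infinite-dimensional space is {\it transitive} if it
has no non-trivial closed invariant subspaces.

The inequalities of Sakhnovich, Krein and Matsaev estimate a compact
quasinilpotent operator by its imaginary part. Matsaev and Sodin \cite{MS}
extended them by means of entire functions, and Long \cite{Long} recently
found the best constant in Matsaev's inequality. A principal application of
this theory is Matsaev's theorem \cite{M}: if $N$ is selfadjoint and
$K\in S_\omega$, then $N+K$ is not transitive. It can be proved in two steps.
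Perturbation determinants give a bound $M(|{\rm Im}\,z|)$ for the resolvent,
where $M$ satisfies Levinson's condition
$$\int_0^1\log^+\log^+M(y)\,dy<\infty .$$
Then a theorem of Lyubich and Matsaev \cite{LM} produces an invariant
subspace. Both steps are local. They apply to any normal $N$ whose spectrum
is a line segment near one of its points (cf. \cite[Chapter~6]{RR}).

The two conditions have long been known to be sharp for triangular truncation
\cite{GK2} and for spectral decomposition \cite{LM}. Their sharpness for
invariant subspaces is a different matter, since it requires transitive
operators. Enflo \cite{E} and Read \cite{R} constructed such operators in
Banach spaces. In Hilbert space, a negative solution of the invariant
subspace problem appeared only in 2026; see \cite{Q}, which gives
quasinilpotent examples, and the work cited there. In the positive direction,
Guo, Jiang, Wang and Zhu \cite{GJWZ} proved that a trace class perturbation
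of a normal, or even subnormal, operator is never transitive.

Here we show that both classical conditions are exact. The mere existence of
a transitive operator is not claimed as new. Our construction uses no results
of \cite{Q}, and we make no claim as to how the two methods are related.

\subsection*{1. Results and questions}

Put
$$I=[-1,1],\qquad \Sigma_\rho=I\cup\{|z|\le\rho\},\qquad 0<\rho\le1 .$$
An operator is {\it diagonal} if it has an orthonormal basis of eigenvectors.
By $\{\delta_j\}$ we denote a positive non-increasing sequence tending to
zero.

\begin{procl}{Theorem 1}
Let $0<\rho<1$, and let $N$ be a diagonal operator with spectrum
$\Sigma_\rho$. A transitive operator $N+K$ with $s_j(K)\le\delta_j$ for all
$j$ exists if and only if
$$\sum_j\frac{\delta_j}{j}=\infty .\eqno(1.1)$$
\end{procl}

A two-sided ideal which contains a compact operator contains all operators
with smaller singular values. Hence, {\it $S_\omega$ is the largest ideal
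$\mathcal J$ of compact operators such that each $N+K$, $K\in\mathcal J$, has
a non-trivial invariant subspace.} The radius $\rho$ may be arbitrarily
small.

The disk can be removed if we prescribe the growth of the resolvent instead
of the singular values.

\begin{procl}{Theorem 2}
Let $M$ be a non-increasing function on $(0,\infty)$ such that $M(y)\ge2/y$,
and $y^4\log M(y)\to\infty$ as $y\to0$. A transitive operator $T$ with
$$\spec T=I,\qquad \|(T-z)^{-1}\|\le M(|{\rm Im}\,z|)\quad
({\rm Im}\,z\ne0)$$
exists if and only if
$$\int_0^1\log^+\log^+M(y)\,dy=\infty .\eqno(1.2)$$
\end{procl}

The two lower bounds imposed on $M$ lie far below the critical growth. For
example, the growth $\log\log M(y)=1/(y|\log y|)$ near $0$ is compatible with
transitivity, while $1/(y\log^2y)$ is not.

When the disk covers the segment, much smaller perturbations suffice.

\begin{procl}{Theorem 3}
Let $N$ be a diagonal operator whose spectrum is the closed unit disk, and let
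$$\limsup_{j\to\infty}\sqrt j\,\delta_j=\infty .\eqno(1.3)$$
Then there is a transitive operator $N+K$ with $s_j(K)\le\delta_j$ for all
$j$. In particular, $K$ can be chosen in $\bigcap_{p>2}S_p$.
\end{procl}

Pearcy's problem on rank one perturbations (see \cite{GG}), which was solved
in \cite{GJWZ}, was posed for these very operators $N$.

Two questions remain open here. {\it Is Theorem~1 true for $\rho=0$?} We do
not even decide whether an operator with compact imaginary part can be
transitive. Over the real field it cannot, by a theorem of Simoni\v c
\cite{S}. {\it Can a perturbation of a normal operator of class $S_p$,
$1<p\le2$, be transitive?} In both cases, our proof of Lemma~3 below breaks
down.

The ``only if'' parts of Theorems~1 and~2 are classical in essence, and are
proved in the appendix. In the construction, we use the known idea of
approximating normal matrices by nilpotent ones \cite{H}, \cite{AFV}, and the
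standard embedding of a contraction into a backward shift. As in Read's work,
compactness reduces each step to finitely many polynomials.

\subsection*{2. Proofs of Theorems 1 and 3}

In this section, either $\rho<1$ and (1.1) holds, or $\rho=1$ and (1.3)
holds. Note that (1.1) implies (1.3), and (1.3) implies $\sum\delta_j=\infty$.
We set
$$\Sigma=\Sigma_\rho,\qquad\lambda=(1+\rho)/2,\qquad\|p\|_F=\max_F|p| .$$
A {\it matrix} is an operator in a finite-dimensional Hilbert space.

For $t\ge0$, let $s(t,K)=s_{\lfloor t\rfloor+1}(K)$ and
$\delta(t)=\delta_{\lfloor t\rfloor+1}$. We measure perturbations by
$$[K]=\inf\{\eps>0:\ s(\eps t,K)\le\eps\,\delta(t)\ \text{ for all }t\ge0\}.$$
Since $s(t,K)$ is the distance from $K$ to the operators of rank at most $t$,
$$[K+K']\le[K]+[K'],\qquad [XKY]\le\max(1,\|X\|\,\|Y\|)\,[K],\qquad
\|K\|\le\delta_1[K].$$
The following properties also follow at once from the definition:
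\begin{itemize}
\item $[K]<1$ implies that $s_j(K)\le\delta_j$ for all $j$;
\item if $s_j(K)\le\eps\delta(j/\eps)$ for all $j$, then $[K]\le\eps$;
\item the set $\{K:[K]\le\eps\}$ is closed in the operator norm;
\item for operators of bounded rank, $[K]\to0$ uniformly as $\|K\|\to0$.
\end{itemize}

A {\it stage} consists of a nilpotent matrix $A$ in a space $H$, a second
Hilbert norm $|\cdot|\le\|\cdot\|$ on $H$ with respect to which $A$ has norm
less than $\rho$, and a finite set $\F$ of polynomials vanishing at $\lambda$.

\begin{procl}{Proposition}
Let $(H,A,|\cdot|,\F)$ be a stage, $0<\eps<1$, and $\mu\in\Sigma$. There are
a stage $(H',A',|\cdot|',\F')$ with $H'\supset H$, $\F'\supset\F$, and a
normal matrix $N'$ in $H'\ominus H$ with $\mu\in\spec N'\subset\Sigma$, which
have the following properties. Here $P$ is the orthogonal projector onto $H$.
\begin{itemize}
\item[\rm(a)] $[A'-A\oplus N']\le\eps$, and
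$\|p(A')-p(A)\oplus p(N')\|\le\eps$ for $p\in\F$.
\item[\rm(b)] $|x|'\ge|Px|$ for $x\in H'$.
\end{itemize}
Further, let $x\in H'$, $\|x\|\le1$, $|Px|\ge\eps$, and
$\theta=\|x-Px\|/|Px|+\eps$.
\begin{itemize}
\item[\rm(c)] For each $w\in H$ with $\|w\|\le1$, there is $p\in\F'$ such that
$\|p\|_I\le1$ and $\|p(A')x-w\|\le5\theta$.
\item[\rm(d)] Let $p\in\F$, $\|p\|_I\le2$, $w=p(A)Px$ and $\|w\|\le2$. Then
there is $p'\in\F'$ such that
$$\|p'-p\|_\Sigma\le\eps,\qquad\|Pp'(A')x-w\|\le\eps,\qquad
\|(1-P)p'(A')x\|\le8\theta .$$
\end{itemize}
\end{procl}

Property (c) starts the approximation of a target $w$, with no control of
$\|p\|_\Sigma$. Property (d) carries the approximation to the next stage,
with an error which does not depend on $\|p\|_\Sigma$. We deduce the theorems
first, and prove the proposition afterwards.

\pf{Construction of the transitive operator}
Start with $H_1=\mathbb C$, $A_1=N_1=0$, $|\cdot|_1=\|\cdot\|$ and
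$\F_1=\emptyset$. Apply the proposition repeatedly, with $\eps_n=2^{-n-1}$
and with a sequence $\{\mu_n\}$ dense in $\Sigma$. We get stages
$(H_n,A_n,|\cdot|_n,\F_n)$ and normal matrices $N_n$. Let $\mathcal H$ be the
completion of $\bigcup H_n$, let $P_n$ be the projector onto $H_n$, and let
$$T_n=A_n\oplus N_{n+1}\oplus N_{n+2}\oplus\cdots .$$
By (a), $T_n$ converge in norm to an operator $T$ with $[T-T_1]\le1/2$, and
$$\|p(T)-p(T_m)\|\le2\eps_m\qquad\text{for }p\in\F_m .\eqno(2.1)$$

The eigenvalues of each of the diagonal operators $T_1$ and $N$ are dense in
$\Sigma$, which has no isolated points. Going back and forth, we enumerate
them so that the $j$-th ones differ by at most $\delta(4j)/4$. After
identification of the two eigenbases, $[T_1-N]\le1/4$. Hence
$s_j(T-N)\le\delta_j$.

We show that each unit vector $x$ is cyclic for $T$. By (b), there is $c>0$
such that $|P_nx|_n\ge c$ for all large $n$. Therefore, the numbers
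$$\theta_n=\frac{\|(P_{n+1}-P_n)x\|}{|P_nx|_n}+\eps_n$$
are square summable. Fix a unit vector $w\in\bigcup H_n$ and $0<\alpha<1$.
Choose $n$ so large that $w\in H_n$, $|P_nx|_n\ge c\ge\eps_n$, and
$$5\theta_n+\sum_{m>n}\eps_m+8\Big(\sum_{m>n}\theta_m^2\Big)^{1/2}\le\alpha .
\eqno(2.2)$$
We find polynomials $p_m\in\F_m$, $m>n$, such that $\|p_m\|_I\le2$ and the
vectors $w_m=p_m(A_m)P_mx$ satisfy $\|w_m-w\|\le\alpha$.

The polynomial $p_{n+1}$ is given by (c), applied to $P_{n+1}x$. Given $p_m$,
we apply (d) to $P_{m+1}x$ and obtain $p_{m+1}$ with
$\|p_{m+1}-p_m\|_\Sigma\le\eps_m$ and
$$w_{m+1}=w_m+a_m+b_m,\qquad\|a_m\|\le\eps_m,\quad
b_m\in H_{m+1}\ominus H_m,\quad\|b_m\|\le8\theta_m .$$
The vectors $b_m$ are mutually orthogonal, so (2.2) gives
$\|w_{m+1}-w\|\le\alpha$. Also $\|p_{m+1}\|_I\le1+\sum_l\eps_l\le2$. Thus the
induction continues.

By (2.1), and since $\|p(N_l)\|\le\|p\|_\Sigma$ for all $l$,
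$$\|p_m(T)x-w_m\|\le2\eps_m+\big(\|p_{n+1}\|_\Sigma+1\big)\|x-P_mx\|
\to0,\qquad m\to\infty .$$
So $w$ lies within $\alpha$ of the cyclic subspace of $x$. Since $w$ and
$\alpha$ are arbitrary, $T$ is transitive. $\Box$

\medskip
The proof of the proposition uses three lemmas.

\begin{procl}{Lemma 1}
Let $(F,b,b')$ be either $(\Sigma,\lambda,0)$ or $(I,0,\lambda)$. Let $f$ be
a polynomial with $f(b)=0$, and let $d\ge1$. There are polynomials $r$ with
arbitrarily small norm $\|r\|_F$ such that
$$r\equiv f \pmod{(z-b)^d},\qquad r\equiv0\pmod{(z-b')^d}.$$
\end{procl}

\pf{Proof}
Let $f_1$ be any polynomial satisfying both congruences. For small $t>0$,
there is $\zeta$ with $\dist(\zeta,F)=|\zeta-b|=t$. The function
$\varphi(z)=(z-b)/(z-\zeta)$ is bounded by $2$ on $F$. Hence, on $F$,
$$f_1\,(1-\varphi^d)=\frac{f_1}{z-b}\,(b-\zeta)\,
(\varphi+\dots+\varphi^d)=O(t).$$
The complement of $F$ is connected. By Runge's theorem, we may replace
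$1/(z-\zeta)$ in $\varphi$ by a polynomial close to it on $F$. Then
$r=f_1(1-\varphi^d)$ is as required. $\Box$

\medskip
We say that a matrix $X$ {\it moves to $b$ in $F$} if, for each $\eps>0$,
there are a normal matrix $D$ with spectrum in $F$ and a matrix $X'$ such that
$$\spec X'=\{b\},\qquad[X'-X\oplus D]\le\eps .$$
Let $I_\gamma=\{z\in\Sigma:\dist(z,I)\le\gamma\}$.

\begin{procl}{Lemma 2}
{\rm(i)} Each matrix with spectrum in $\Sigma$ moves to $\lambda$ in
$\Sigma$.

{\rm(ii)} Each matrix with spectrum $\{\lambda\}$ moves to $0$ in $I_\gamma$,
for every $\gamma>0$.

{\rm(iii)} If $\rho<1$, each matrix with spectrum in $I$ moves in $I$ to any
point of $(-1,1)$.
\end{procl}

\pf{Proof}
The class of matrices which move to $b$ in $F$ is closed under orthogonal
sums and under limits in a fixed dimension. It is also closed under a
similarity $S$, since $S\oplus1$ is fixed before $\eps$ is chosen.
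Approximating by matrices with distinct eigenvalues, we get the following rule.
\begin{itemize}
\item[$(*)$] If all points of a set $G$ without isolated points move to $b$
as $1\times1$ matrices, then so does each matrix with spectrum in
$\overline G$.
\end{itemize}
Moves can be composed: if $X$ moves to $c$, and all matrices with spectrum
$\{c\}$ move to $b$, then $X$ moves to $b$.

\smallskip
{\it Moves in a disk.} Consider the nilpotent weighted shift in $\mathbb C^n$,
$$We_j=w_je_{j+1},\qquad w_j=\min\big(1,\,3j/n,\,3(n-j)/n\big).\eqno(2.3)$$
We have $\|W^*W-WW^*\|\le6/n$. By a theorem of Kachkovskiy and Safarov
\cite{KS}, each matrix $X$ lies within $C\|X^*X-XX^*\|^{1/2}$ of a normal
one, with an absolute constant $C$. (For weighted shifts, such approximation
goes back to Berg \cite{B}.) After rescaling, we get a normal $U$ with
$\|U\|=1$ and $\|W-U\|\le C'n^{-1/2}$. So $[W-U]\le\eps$ whenever
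$C'n^{-1/2}\le\eps\delta(n/\eps)$. By (1.3), this holds for infinitely many
$n$.

Multiplying $W$ and $U$ by a unimodular constant, we make $1$ an eigenvalue
of $U$. The matrices $c+(a-c)W$ and $c+(a-c)U$ show that, for $|a-c|\le1$,
$$a\ \text{ moves to $c$ in the disk }\ |z-c|\le|a-c|.\eqno(2.4)$$

\smallskip
{\it Moves in a segment.} Let $\rho<1$. We use a discrete form of the
extremal Volterra operators of Gohberg and Krein \cite[Chapter~III]{GK2}. Put
$a_j=\eps\delta(2j/\eps)$. By (1.1), there is $m$ with
$\sum_{j\le m}a_j/(2j-1)\ge1$. For $n>2m$, define a nilpotent $n\times n$
matrix by
$$V_{kl}=\frac4n\sum_{j\le m}a_j\sin\frac{\pi(2j-1)(k-l)}n\quad(k>l),
\qquad V_{kl}=0\quad(k\le l).$$
The vectors $(e^{\pm i\pi(2j-1)k/n})_k$, $j\le m$, are mutually orthogonal.
Hence the non-zero eigenvalues of ${\rm Im}\,V$ are $\pm a_j$, and
$[{\rm Im}\,V]\le\eps$. On the other hand, as $n\to\infty$,
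$$\|{\rm Re}\,V\|\ge\frac1n\sum_{k,l}V_{kl}\to
4\sum_{j\le m}a_j\int_0^1(1-u)\sin\big(\pi(2j-1)u\big)\,du
=\frac4\pi\sum_{j\le m}\frac{a_j}{2j-1}>1 .$$
We fix a large $n$ and multiply $V$ by a real number of modulus at most one,
so that ${\rm Re}\,V$ has norm $1$ and the eigenvalue $1$. As above, it
follows that for real $a,c$ with $|a-c|\le1$,
$$a\ \text{ moves to $c$ in the real segment }\ |t-c|\le|a-c|.\eqno(2.5)$$

By (2.5) and $(*)$, each matrix with spectrum in $I$ moves to $0$ in $I$.
Likewise, a matrix with real spectrum $\{a\}$ moves to $c$ in $I$ if
$|a-c|<1-|c|$. Finitely many such moves give (iii), and hence (ii). By (2.4),
(2.5) and $(*)$, each matrix with spectrum in $\Sigma$ moves to $0$ in
$\Sigma$. Together with (iii), this gives (i). The lemma is proved for
$\rho<1$.

\smallskip
{\it The case $\rho=1$.} Let $G$ be a subdomain of the unit disk. Applying
(2.4) and $(*)$ along a chain of small disks, we see that any point of $G$
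moves to any other one in $\overline G$. By $(*)$, each matrix with spectrum
in $\overline G$ moves in $\overline G$ to any point of $G$. This gives (ii).

It remains to reach the boundary point $\lambda=1$. Given $\eps$, choose
$0<r<1$ so that $[R]\le\eps$ for all rank one operators $R$ of norm at most
$r$. Move the given matrix to $1-r$, and perturb the result slightly so that
its eigenvalues become distinct. Then map the disk $|z-(1-r)|<r$ affinely
onto the unit disk. This reduces (i) to the following assertion.

{\it Let $X$ be a $d\times d$ matrix with distinct eigenvalues in the open
unit disk. For each $\eps>0$, there are a unitary matrix $U$, a contraction
$R$ of rank at most one, and a matrix $X'$ with spectrum $\{1\}$, such that
$[X'-X\oplus(U+R)]\le\eps$.}

Let $L$ be the span of the functions $1/(1-az)$, $a\in\spec X$, in the Hardy
space $H^2$. Let $B_0$ be the restriction of the backward shift to $L$. Then
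$X=YB_0Y^{-1}$ for some $Y$, which we fix with very small norm. Next, fix
$\eta>0$, very small depending on $Y$. Let $\Theta$ be the Blaschke product
with zeros $1-\eta\delta(j/\eta)$, $j\le m$, and let $B$ be the backward
shift on $H^2\ominus\Theta H^2$. These zeros are the eigenvalues of $B$.
Changing the diagonal in a triangular form of $B$, we get a matrix $B'$ with
spectrum $\{1\}$ and $[B'-B]\le\eta$.

Since $\sum\delta_j=\infty$, we have $\Theta\to0$ pointwise in the disk as
$m\to\infty$. So there are isometries $L\to H^2\ominus\Theta H^2$ which tend
to the inclusion of $L$ into $H^2$. We identify $L$ with its image, and write
$B=(B_{ij})$ with respect to $L\oplus L^\perp$. Then
$$B_{11}\to B_0,\qquad\|B_{21}\|\to0,\qquad\|B_{12}\|\le1 .$$
Therefore $(Y\oplus1)B(Y\oplus1)^{-1}$ differs from $X\oplus B_{22}$ by a
matrix of rank at most $2d$ and norm at most $\|Y\|+o(1)$.

The matrix $1-BB^*$ has rank one, and
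$1-B_{22}B_{22}^*=(1-BB^*)_{22}+B_{21}B_{21}^*$. Let $U$ be the unitary
factor in the polar decomposition of $B_{22}$. Then $B_{22}-U$ has rank at
most $d+1$, and its singular values satisfy $s_1\le1$,
$s_2\le\|B_{21}\|^2$. We take for $R$ its leading rank one part, and set
$X'=(Y\oplus1)B'(Y\oplus1)^{-1}$ with large $m$. $\Box$

\medskip
By a {\it cell} we mean a matrix similar to a single Jordan block. We need
two elementary facts.
\begin{itemize}
\item[(J1)] Let a matrix have only one eigenvalue, and let a chain of its
invariant subspaces be given. An arbitrarily small perturbation turns it into
a cell with the same eigenvalue, for which the chain is still invariant.
\item[(J2)] Let $J$ be a cell with eigenvalue $b$, let $E$ be its invariant
subspace, and let $u\notin E$. Then each vector of $E$ equals $f(J)u$ for a
polynomial $f$ with $f(b)=0$.
\end{itemize}
For (J1), refine the chain to a complete invariant flag, and make all entries
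next to the diagonal non-zero. For (J2), note that the invariant subspaces of
$J$ form a chain, and that $J-b$ maps each non-zero one onto the preceding
one.

\begin{procl}{Lemma 3}
Let $(H,A,|\cdot|,\F)$ be a stage, $\mu\in\Sigma$, $k\ge1$, and
$\eps,\eta>0$. There are a cell $J$ with eigenvalue $\lambda$ in a space $E$,
its invariant subspaces $E_1\supset\dots\supset E_k$, a normal matrix $N_0$
in $E$ with $\mu\in\spec N_0\subset\Sigma$, and a linear map $\Gamma:H\to E$,
such that
$$[J-N_0]\le\eta,\qquad[\Gamma A-J\Gamma]\le\eta,$$
and
$$\dist(\Gamma v,E_i)=\eps\sqrt i\,|v|\qquad(v\in H,\ 1\le i\le k).
\eqno(2.6)$$
\end{proc\
l}

\pf{Proof}
Let $d=\dim H$, and choose $Q:H\to H$ with $\|Qv\|^2=|v|^2-|Av/\rho|^2$. Take
the shift (2.3) with $[W-U]$ small, and with $n$ so large that $w_j=1$ for
$l-d<j\le l$, for some $l$. In the space $F=\mathbb C^n\otimes H$, put
$$X=\rho W\otimes1,\qquad
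\iota v=\sum_{j=0}^{d-1}e_{l-j}\otimes Q(A/\rho)^jv,\qquad
F_-=\operatorname{span}\{e_j:j>l\}\otimes H .$$
The subspace $F_-$ is $X$-invariant and orthogonal to $\iota H$. Since
$A^d=0$, we have $\|\iota v\|=|v|$, and $Z=X\iota-\iota A$ maps $H$ into
$F_-$.

The two diagonal blocks of $X$, in $F_-$ and in $F\ominus F_-$, are
nilpotent. We move each of them to $\lambda$ by Lemma~2(i), and keep the
off-diagonal block. This gives a matrix $X'$ with spectrum $\{\lambda\}$ in a
larger space $F'$, and a normal $D$ with spectrum in $\Sigma$, such that
$[X'-X\oplus D]$ is as small as we wish. Moreover, $X'$ has an invariant
subspace $F'_-\supset F_-$ orthogonal to $\iota H$.

The spectra of $X'$ and $A$ are disjoint. So the Sylvester equation
$X'\iota'-\iota'A=-Z$ has a solution $\iota':H\to F'_-$. For
$\Gamma_0=\iota+\iota'$, we get
$$X'\Gamma_0-\Gamma_0A=(X'-X\oplus D)\iota,\qquad
\dist(\Gamma_0v,F'_-)=|v| .$$

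Let $J_0$ be the orthogonal sum of $k$ copies of $X'$ and of a matrix
obtained by moving the scalar $\mu$ to $\lambda$. Put
$$\Gamma=\eps\,(\Gamma_0,\dots,\Gamma_0,0),\qquad
E_i=(F'_-)^{\oplus i}\oplus(F')^{\oplus(k-i)}\oplus0 .$$
Then (2.6) holds. The numbers $k$, $d$, $\eps$ were fixed before all
approximations were made. So we can have both required estimates for $J_0$,
with $\eta/2$ in place of $\eta$. Finally, with $\Gamma$ fixed, we turn $J_0$
into a cell $J$ by (J1). $\Box$

\pf{Proof of the Proposition}
A polynomial is Lipschitz on each ball of matrices, uniformly in the
dimension. Hence there is $\eta>0$ such that (a) follows from
$$[A'-A\oplus N']\le3\eta,\qquad\|N'\|\le1 .\eqno(2.7)$$
Apply Lemma~3 with this $\eta$ and with $k>\eps^{-4}$. In $H\oplus E$, put
$$S(v,\xi)=(v,\xi+\Gamma v),\qquad B=S(A\oplus J)S^{-1}
=\begin{pmatrix}A&0\\ \Gamma A-J\Gamma&J\end{pmatrix}.$$
Then $[B-A\oplus N_0]\le2\eta$, and for each polynomial $q$,
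$$q(B)(v,\xi)=\big(q(A)v,\ \Gamma q(A)v+q(J)u\big),\qquad u=\xi-\Gamma v .
\eqno(2.8)$$

\smallskip
{\it Step 1. Corrections of polynomials.}
Let $\|v\|\le1$, $\|\xi\|\le1$, $|v|\ge\eps$, and put
$\theta_0=\|\xi\|/|v|+\eps$. Let $i$ be the least positive integer with
$\eps\sqrt i\,|v|>\|\xi\|$. Then $i\le k$ and $\eps\sqrt i\le\theta_0$. By
(2.6), $u\notin E_i$; in particular, $u\ne0$.

Let $w\in H$, $\|w\|\le2$. Again by (2.6),
$\dist(\Gamma w,E_i)\le\theta_0\|w\|$. So (J2) gives a polynomial $f$ with
$f(\lambda)=0$ and $\|\Gamma w+f(J)u\|\le\theta_0\|w\|$.

For $p\in\F\cup\{0\}$, apply Lemma~1 on $\Sigma$ to $f-p$, with
$d\ge\dim(H\oplus E)$, and add the result to $p$. We obtain a polynomial
$p'$ such that
$$p'(\lambda)=0,\qquad p'(A)=p(A),\qquad\|p'-p\|_\Sigma\le\eps,\eqno(2.9)$$
$$\|\Gamma w+p'(J)u\|<\theta_0\|w\|+\eps .\eqno(2.10)$$
The triples $(v,\xi,w)$ range over a compact set, and (2.10) is an open
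condition. Therefore, all polynomials $p'$ can be taken from one finite set
$\mathcal G$.

\smallskip
{\it Step 2. The new matrix and the new norm.}
Choose $\gamma>0$ so that $\|q\|_{I_\gamma}\le\|q\|_I+\eps$ for all
$q\in\mathcal G$. By Lemma~2(ii), there are a normal matrix $D$ in a space
$L$, with spectrum in $I_\gamma$, and a nilpotent matrix $V$ in $E\oplus L$
with $[V-J\oplus D]$ as small as we wish. Put
$$H'=H\oplus E\oplus L,\qquad N'=N_0\oplus D,\qquad A''=S(A\oplus V)S^{-1},$$
where $S$ is extended by the identity on $L$. Since $\Gamma$ and $\mathcal G$
are already fixed, we can arrange that
$$[A''-B\oplus D]<\eta,\qquad
\|q(A'')-q(B)\oplus q(D)\|<\eps\quad(q\in\mathcal G).\eqno(2.11)$$

With respect to $H\oplus(E\oplus L)$, the matrix $A''$ is lower triangular,
with diagonal blocks $A$ and $V$. Let $t>0$. Since $V$ is nilpotent, it has
norm at most $t$ in some Hilbert norm $h$ on $E\oplus L$. We multiply $h$ by
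a small constant, so that $h\le\|\cdot\|$ and the off-diagonal block of
$A''$ has norm at most $t$ from $|\cdot|$ to $h$. Put
$$|x|'=\big(|Px|^2+h(x-Px)^2\big)^{1/2}.$$
Then (b) holds, and $|x|'\le\|x\|$.

Now, by (J1), we perturb $A\oplus V$ to a nilpotent cell $\widehat A$ which
leaves $H$ invariant, and set $A'=S\widehat AS^{-1}$. We take the
perturbation so small that (2.11) holds for $A'$ in place of $A''$, and
$$|(A'-A\oplus0)x|'\le3t\,|x|',\qquad x\in H'.\eqno(2.12)$$
Then (2.7) holds. For small $t$, the norm of $A'$ with respect to $|\cdot|'$
is less than $\rho$.

\smallskip
{\it Step 3. Properties {\rm(d)} and {\rm(c)}.}
Write $x=(v,\xi,\zeta)$. Each of the numbers $\theta_0$, $\|\zeta\|$, $\eps$
is at most $\theta$.

In the situation of (d), take $p'\in\mathcal G$ satisfying (2.9) and (2.10)
with $w=p(A)v$. By (2.8) and (2.11), the vector $p'(A')x$ lies within $\eps$
of
$$\big(w,\ \Gamma w+p'(J)u,\ p'(D)\zeta\big).$$
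The second component has norm at most $2\theta+\eps$. The third has norm at
most $(2+2\eps)\|\zeta\|\le4\theta$. This gives the estimates in (d).

In the situation of (c), take $p'\in\mathcal G$ satisfying (2.9) and (2.10)
with $p=0$ and the given $w$. Then $p'(0)=0$, and $p'(A')x$ lies within
$2\eps$ of $(0,p'(J)u,0)$. Since $u\ne0$, the vector $S^{-1}x=(v,u,\zeta)$ is
not in $H$. By (J2) for $\widehat A$, there is a polynomial $q$ with $q(0)=0$
and $q(\widehat A)S^{-1}x=(w,0,0)$; that is, $q(A')x=(w,\Gamma w,0)$. Hence
$$\|(q+p')(A')x-w\|<\theta+3\eps<5\theta .$$
By Lemma~1 on $I$, the polynomial $q+p'$ is congruent modulo $z^{\dim H'}$ to
a polynomial $p$ with $\|p\|_I\le1$ and $p(\lambda)=0$. Its value at the
nilpotent matrix $A'$ is the same. By compactness, finitely many such $p$
serve all pairs $(x,w)$. We define $\F'$ as the union of this finite set with
$\F\cup\mathcal G$. $\Box$

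\subsection*{3. Proof of Theorem 2}

We need a resolvent estimate of the kind due to Matsaev \cite{M}. Its proof
is standard, and is given in the appendix. Let
$\nu(t;K)={\rm card}\{j:s_j(K)>t\}$.

\begin{procl}{Lemma 4}
Let $T=N+K$, where $N$ is normal and $K$ is compact. Suppose that the open
disk of radius $r$ centered at $z_0=x+ir$ meets neither $\spec N$ nor
$\spec T$. Then
$$\log\|(T-x-iy)^{-1}\|\le Cy^{-2}\big(1+\nu(y/4;K)\big),\qquad0<y\le r,$$
where $C$ depends only on $r$ and on upper bounds for $\|K\|$ and
$\|(T-z_0)^{-1}\|$.
\end{procl}

Passing to adjoints, we get the same estimate in the lower half-plane.

Assume (1.2), and put
$$\delta_j=\sup\{t\in(0,1]:\ \log M(4t)\ge j^2\},\qquad
\nu(t)={\rm card}\{j:\delta_j>t\}.$$
For small $t$, we have
$\sqrt{\log M(8t)}-1\le\nu(t)\le\sqrt{\log M(4t)}$. Since
$$\sum_j\frac{\delta_j}j=\int_0^\infty\sum_{j\le\nu(t)}\frac1j\,dt
\ge\int_0^\infty\log\big(1+\nu(t)\big)\,dt ,\eqno(3.1)$$
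condition (1.1) holds. For an operator $X$ with real spectrum, set
$$\mathcal R(X)=\sup_{{\rm Im}\,z\ne0}
\frac{\|(X-z)^{-1}\|}{M(|{\rm Im}\,z|)} .$$
If $X$ is selfadjoint, then $\mathcal R(X)\le1/2$.

\begin{procl}{Claim}
Let $X$ be a matrix with $\mathcal R(X)<1$. There is $\eta>0$ with the
following property. If $D$ is a selfadjoint matrix of any size with
$\|D\|\le1$, and $X'$ is a matrix with real spectrum and
$[X'-X\oplus D]\le\eta$, then $\mathcal R(X')<1$.
\end{procl}

\pf{Proof of the Claim}
Let $\eta<1$ and $y=|{\rm Im}\,z|$. Apply Lemma~4 to $X'$, with
$N=0\oplus D$ and $r=\|X\|+\delta_1+2$. For small $y$, we get
$$\log\|(X'-z)^{-1}\|\le Cy^{-2}\big(1+\operatorname{rank}X+
\sqrt{\log M(y)}\,\big),$$
where $C$ does not depend on $D$ and $X'$. Since $y^4\log M(y)\to\infty$, the
right-hand side is at most $\log(M(y)/2)$ for $y\le y_0=y_0(X)$.

For $y\ge y_0$, the resolvent of $X\oplus D$ is bounded by $cM(y)\le M(y_0)$,
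where $c=\max(\mathcal R(X),1/2)<1$. So the Neumann series bounds the
resolvent of $X'$ by $cM(y)/(1-\eta\delta_1M(y_0))$. It suffices to take
$\eta$ small. $\Box$

\medskip
We repeat the construction of Section~2 with $\rho=1/2$, with $\{\mu_n\}$
dense in $I$, and with two changes. Denote by $C_n$ the operator $A_n$ acting
in the space $(H_n,|\cdot|_n)$.

First, in the proof of Lemma~3, we take $F=(H_n,|\cdot|_n)$, $X=C_n$,
$F_-=0$, and the identity map for $\iota$. Second, we make all moves in $I$,
using Lemma~2(iii).

Now $N_{n+1}$ is the orthogonal sum of $k$ copies of $C_n$ and of a
selfadjoint matrix with spectrum in $I$. It is no longer normal. However,
$\|C_n\|<\rho$, and von Neumann's inequality gives
$\|p(N_{n+1})\|\le\|p\|_\Sigma$. This is the only property of $N_{n+1}$ which
was used in the proof of transitivity. Hence the limit $T$ is transitive.

We can keep the inequalities $\mathcal R(A_n)<1$ and $\mathcal R(C_n)<1$
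throughout the induction. They hold for $n=1$. The number $k$ depends only on
$\eps_n$, and $\eta$ in (2.7) may be decreased at will. So the claim, applied
to $X=A_n\oplus C_n^{\oplus k}$, gives $\mathcal R(A_{n+1})<1$. The number
$t$ in (2.12) is chosen after the dimension of $H_{n+1}$ is fixed. So the
claim, applied to $X=C_n$ and $D=0$, gives $\mathcal R(C_{n+1})<1$.

Thus each $T_n$ has real spectrum and $\mathcal R(T_n)\le1$. These resolvent
bounds pass to the norm limit $T$. The spectrum of a transitive operator
coincides with its essential spectrum, because neither the operator nor its
adjoint has eigenvalues. Since $T-T_1$ is compact, $\spec T$ is the essential
spectrum of $T_1$. This set is real and lies in the unit disk. It contains
$I$, since the points $\mu_n$ are eigenvalues of $T_1$. Hence $\spec T=I$.
$\Box$

\subsection*{Appendix. Proofs of Lemma 4 and of the ``only if'' parts}

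\pf{Proof of Lemma 4}
Write $K=K_0+K_1$, where $K_0$ has rank $\nu=\nu(y/4;K)$,
$\|K_0\|\le\|K\|$, and $\|K_1\|\le y/4$. In the disk
$|\zeta-z_0|\le r-y/2$, the resolvent $R(\zeta)=(N+K_1-\zeta)^{-1}$ has norm
at most $4/y$. In this disk, the determinant
$\Delta(\zeta)=\det(1+K_0R(\zeta))$ has no zeros, and
$$|\Delta|\le L^\nu,\qquad\|(1+K_0R)^{-1}\|\le L^\nu/|\Delta|,\qquad
L=1+4\|K\|/y$$
(see \cite[Chapter~V]{GK1}). Further,
$$|\Delta(z_0)|^{-1}=\big|\det\big(1-K_0(T-z_0)^{-1}\big)\big|\le L_0^\nu,
\qquad L_0=1+\|K\|\,\|(T-z_0)^{-1}\| .$$
We apply Harnack's inequality to the non-negative harmonic function
$\log(L^\nu/|\Delta|)$. Since $(T-\zeta)^{-1}=R(1+K_0R)^{-1}$, we obtain
$$\log\|(T-x-iy)^{-1}\|\le\log\frac4y+\frac{4r\nu}y\log(LL_0).\qquad\Box$$

\pf{Theorem 2, the ``only if'' part}
We prove the local form of the Lyubich--Matsaev theorem. {\it Suppose that
$\spec T$ contains an open real interval $I_0$, and that
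$\|(T-x-iy)^{-1}\|\le M(|y|)$ for $x\in I_0$, $0<|y|\le r$. If $M$ is
non-increasing and $\int_0^r\log^+\log^+M<\infty$, then $T$ is not
transitive.}

We use Levinson's theorem \cite[Theorem~XLIII]{L}: under this condition on
$M$, the functions analytic in a rectangle and bounded there by $M(|y|)$ form
a locally bounded family. We may assume that $T$ and $T^*$ have no
eigenvalues.

Fix $\mu\in I_0$ and a small $t>0$, and put $T_0=(T-\mu)/t$. If a function
$\sum g_jz^j$ in the vector Hardy space is orthogonal to $(T_0-z)h(z)$ for
all vector polynomials $h$, then $g_j=T_0^{*j}g_0$. Suppose that no non-zero
vector has a bounded orbit under $T_0^*$. Then, for each vector $v$, there
are polynomials $h_n$ with $(T_0-z)h_n(z)\to v$ locally uniformly in the unit
disk. By Levinson's theorem, the vectors $h_n(0)$ are bounded. Passing to a
weak limit, we see that $v$ is in the range of $T_0$. So $T_0$ is invertible,
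a contradiction.

Thus there is $g\ne0$ with $\|(T-\mu)^{*j}g\|=O(t^j)$. In the same way, for
another point $\mu'\in I_0$, there is $f\ne0$ with
$\|(T-\mu')^jf\|=O(t^j)$. We take $2t<|\mu-\mu'|$. For each polynomial $p$,
the binomial formula gives
$$(\mu-\mu')^j\langle p(T)f,g\rangle=
\big\langle\big((T-\mu')-(T-\mu)\big)^jp(T)f,\,g\big\rangle
=O\big((2t)^j\big).$$
Hence $\langle p(T)f,g\rangle=0$, and $f$ is not cyclic. $\Box$

\pf{Theorem 1, the ``only if'' part}
Suppose that $K\in S_\omega$ and that $T=N+K$ is transitive. Then $\spec T$
equals the essential spectrum $\Sigma_\rho$ of $N$. Let $I_0$ be an open
interval with closure in $(\rho,1)$. Near $I_0$, Lemma~4 gives a resolvent
bound with $\log M(y)=Cy^{-2}(1+\nu(y/4;K))$. By (3.1), applied to the
sequence $s_j(K)$, this $M$ satisfies Levinson's condition. This contradicts
the assertion just proved. $\Box$

\end{document}
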